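\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\F{\mathcal F}
\def\G{\mathbf G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Schwarzian equations, arithmeticity, and fiber products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a meromorphic projective structure on a compact Riemann surface which is preserved by infinitely many algebraic correspondences comes either from a one-dimensional algebraic group or from an arithmetic Fuchsian group. Nothing is assumed about its singularities or monodromy. It follows that an irreducible Schwarzian equation fails to be $\omega$-categorical exactly when it is a rational pullback of the equation of an arithmetic Fuchsian group. This answers a question of Casale, Freitag, and Nagloo for all such equations, while an example of order six shows that for arbitrary differential equations the answer is negative. We also extend Ritt's theorem on differentially algebraic linearizing functions from rational to algebraic functions.
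\end{abstract}

\maketitle

\section{Introduction}

Let $R\in\C(y)$. The \emph{Schwarzian equation} with potential $R$ is
\begin{equation}\label{sch}
\{y,t\}+R(y)(y')^2=0,\qquad\text{where}\quad
\{y,t\}=\Bigl(\frac{y''}{y'}\Bigr)'-\frac12\Bigl(\frac{y''}{y'}\Bigr)^2 .
\end{equation}
Its solutions are inverse to the ratios of independent solutions of $\psi''+\frac12R\psi=0$. We call \eqref{sch} \emph{irreducible} if the Riccati equation $w'+w^2+\frac12R=0$ has no algebraic solution, that is, if this linear equation has Galois group $SL_2(\C)$. We denote by $Y_R$ the set of non-constant solutions of \eqref{sch} in a differentially closed field with field of constants $\C$.

Solutions of a differential equation are called \emph{dependent} if the differential fields they generate are not algebraically independent over $\C$. A set of solutions is \emph{strongly minimal} if its definable subsets are finite or cofinite. It is \emph{geometrically trivial} if every dependent collection contains a dependent pair. A set with both properties is \emph{$\omega$-categorical} if each solution is dependent with only finitely many others. For irreducible \eqref{sch}, the set $Y_R$ is strongly minimal and geometrically trivial (\cite{cfn}, \cite{bcfn1}). The problem considered here is to describe the dependent pairs, and in particular to decide when $Y_R$ is $\omega$-categorical.

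It was long expected that all geometrically trivial strongly minimal sets in differentially closed fields are $\omega$-categorical. Hrushovski proved this in order one (see \cite{hi}). Freitag and Scanlon \cite{fs} disproved it by means of the Schwarzian equation of the $j$-function. Casale, Freitag, and Nagloo \cite{cfn} then treated the equation, with potential $R_\Gamma$, of the uniformizer of a genus zero Fuchsian group $\Gamma$ of finite covolume. They showed that it fails to be $\omega$-categorical exactly when $\Gamma$ is arithmetic, and asked whether \emph{all} failures of $\omega$-categoricity arise from arithmetic Fuchsian groups (see also \cite{nag}). Triangle equations with generic exponents were treated in \cite{bcfn1}. A general potential has non-discrete monodromy and may have apparent or irregular singularities, so there is no Fuchsian group to start from. As far as we know, the question has remained open for the equations \eqref{sch}.

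We work in the language of projective structures. A \emph{meromorphic projective structure} $P$ on a compact Riemann surface $X$ assigns to each local coordinate $z$ a meromorphic function $P_z$, subject to the rule
\begin{equation}\label{rule}
P_w=P_z\,(dz/dw)^2+\{z,w\}.
\end{equation}
The same rule defines the pullback $f^*P$ under a non-constant holomorphic map. A potential $R$ is the structure on $\C\P^1$ with $P_y=R$. A Fuchsian group $\Gamma$ of finite covolume defines a structure $P_\Gamma$ on the compactification $X_\Gamma$ of $\Gamma\backslash\H$, whose pullback to $\H$ is zero in the standard coordinate.

A \emph{correspondence} on $X$ is an irreducible curve $Z\subset X\times X$ whose projections $f,g:Z\to X$ are non-constant. We call $Z$ a \emph{symmetry} of $P$ if $f^*P=g^*P$. For a one-dimensional connected algebraic group $A$, that is, for $\C$, $\C^*$, or an elliptic curve, we write $\bar A$ for its smooth compactification.

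\begin{theorem}\label{main}
Let $P$ be a meromorphic projective structure on a compact Riemann surface $X$. Then $P=\pi^*P_0$ for a holomorphic map $\pi:X\to X_0$ and a meromorphic projective structure $P_0$ on $X_0$ satisfying one of the following conditions.
\begin{enumerate}[label=\Roman*.,font=\normalfont\bfseries]
\item The only symmetry of $P_0$ is the diagonal, and the symmetries of $P$ are the components of the curve $\pi(x)=\pi(y)$.
\item $(X_0,P_0)=(X_\Gamma,P_\Gamma)$ for an arithmetic Fuchsian group $\Gamma$.
\item There are a one-dimensional connected algebraic group $A$ and a holomorphic map $\theta:\bar A\to X_0$ such that $\theta^*P_0$ is invariant under translations.
\end{enumerate}
The number of symmetries of $P$ is finite in case {\rm I} and infinite in cases {\rm II} and {\rm III}.
\end{theorem}

For Schwarzian equations, this answers the question above in the affirmative and describes all dependences in the remaining cases.

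\begin{theorem}\label{cat}
Let \eqref{sch} be irreducible. Then there is a non-constant rational function $\pi$ for which one of the following holds.
\begin{enumerate}[label=\arabic*),font=\normalfont]
\item Solutions $y_1,\dots,y_n\in Y_R$ are dependent if and only if $\pi(y_i)=\pi(y_j)$ for some $i\ne j$. In this case $Y_R$ is $\omega$-categorical.
\item There is an arithmetic Fuchsian group $\Gamma$ of genus zero such that
\[
R=(R_\Gamma\circ\pi)\,(\pi')^2+\{\pi,y\},
\]
so that $Y_R=\pi^{-1}(Y_{R_\Gamma})$. In this case $Y_R$ is not $\omega$-categorical.
\end{enumerate}
\end{theorem}

The second alternative is very restrictive.

\begin{corollary}\label{fin}
There is a finite list of potentials such that every irreducible equation \eqref{sch} which is not $\omega$-categorical is a rational pullback of a member of the list. All singular points of such an equation are regular. Their exponent differences $\alpha_1,\dots,\alpha_s\ge0$ are rational and satisfy $\sum(1-\alpha_i)>2$. For each $s$, only finitely many tuples $(\alpha_1,\dots,\alpha_s)$ occur.
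\end{corollary}

For example, every irreducible equation with an irregular singularity or an irrational exponent difference is $\omega$-categorical. So are all but finitely many irreducible triangle equations. The triple $(1/2,1/3,2/7)$ gives an $\omega$-categorical equation, although its monodromy is Galois conjugate to an arithmetic group. The triple $(2/3,0,0)$ does not, although it uniformizes no orbifold: it is the pullback of the equation of $j/1728$ by $\pi=1/(1-y^2)$.

Outside the class of Schwarzian equations, the question has a negative answer.

\begin{theorem}\label{six}
There is an autonomous differential equation of order six over $\C$ whose set of solutions is strongly minimal, geometrically trivial, and not $\omega$-categorical. This set is orthogonal to the solution sets of all irreducible Schwarzian equations.
\end{theorem}

The example comes from a lattice in $PSL_2(\R)^2$. Its proof follows the strategy of \cite{fs}, with the Ax--Schanuel theorem of Mok, Pila, and Tsimerman \cite{mpt} as the main input.

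Theorem~\ref{main} also applies to iteration. Let $\phi\in z\C[[z]]$. If $\Psi$ solves the Schr\"oder or B\"ottcher equation for $\phi$, then $w=\Psi'/\Psi$ satisfies
\begin{equation}\label{jul}
w(\phi(z))\,\phi'(z)=a\,w(z),\qquad a\in\C^*.
\end{equation}
The derivative of a formal solution of the Abel equation does the same. For rational $\phi$, the differentially algebraic solutions of these equations were determined by Ritt \cite{ritt} and by Becker and Bergweiler \cite{bb}. For algebraic $\phi$, modular equations give further examples. We show that nothing essentially different occurs.

\begin{theorem}\label{ritt}
Let $\phi\in z\C[[z]]$ be non-zero and algebraic over $\C(z)$, and assume that no iterate of $\phi$ is the identity. Suppose that \eqref{jul} has a non-zero differentially algebraic solution $w\in\C((z))$. Then there is a non-constant algebraic function $\pi$ with values in a curve $X_0$ such that $(\pi(z),\pi(\phi(z)))$ lies on a correspondence $Z$ of one of the following types:
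\begin{enumerate}[label=\arabic*),font=\normalfont]
\item $X_0=\bar A$, and $Z$ is the closure of a coset of a one-dimensional algebraic subgroup of $A\times A$;
\item $X_0=X_\Gamma$ for an arithmetic Fuchsian group $\Gamma$, and $Z$ is a Hecke correspondence.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{main} adapts the method used by Pakovich \cite{pak} for the Hurwitz existence problem. There, one forms the fiber product of a map with a Galois covering and computes its local degrees. These show that a certain orbifold is good, and a comparison of deck groups then forces the map to decompose. In our situation no orbifold is given, and we use the fiber product of all symmetries at once. Comparing inertia groups across the symmetries produces a finite extension of a Galois group, and hence the factor $\pi$. Over $X_0$, the infinite fiber product is a Galois covering whose ramification defines a good orbifold, and on this orbifold all symmetries are \'etale. At that point Margulis' theorem applies, as in the work of Mochizuki \cite{moc} on \'etale correspondences (see also \cite{kri}).

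Section~\ref{s2} contains preliminaries. Theorems~\ref{main} and \ref{cat} and Corollary~\ref{fin} are proved in Section~\ref{s3}. Sections~\ref{s4} and \ref{s5} are devoted to Theorems~\ref{six} and \ref{ritt}.

\section{Correspondences and orbifolds}\label{s2}

\subsection{Correspondences and fiber products}
We identify a correspondence with its normalization. Let $K$ be the field of meromorphic functions on $X$, let $\Omega$ be an algebraic closure of $K$, and set
\[
\mathcal A=\Aut(\Omega/\C),\qquad H=\Gal(\Omega/K).
\]
For $\sigma\in\mathcal A$, the compositum $K\cdot\sigma K$ is the function field of a correspondence $Z_\sigma$, with $f$ induced by the inclusion of $K$ and $g$ induced by $\sigma$. This field is the fixed field of $H\cap\sigma H\sigma^{-1}$. Every embedding of $K$ into $\Omega$ over $\C$ extends to an element of $\mathcal A$. Hence $\sigma\mapsto Z_\sigma$ identifies the double cosets $H\sigma H$ with the correspondences on $X$. The double coset $H\sigma H$ is the union of $\deg f$ left cosets of $H$.

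A set $\F$ of correspondences is \emph{closed} if it contains the diagonal, the transposes of its members, and all components of compositions of its members. Compositions are computed by fiber products, and the components of the composition of $Z_\sigma$ and $Z_\tau$ are the $Z_\rho$ with $\rho\in H\sigma H\tau H$. Thus closed sets correspond to groups $G$ with $H\subseteq G\subseteq\mathcal A$. The set $\F$ is finite if and only if $[G:H]<\infty$.

\begin{lemma}\label{artin}
Let $H_0\subseteq\mathcal A$ be a group containing $H$ with finite index, and let $K_0$ be its fixed field. Then $[K:K_0]<\infty$ and $H_0=\Gal(\Omega/K_0)$.
\end{lemma}

\begin{proof}
There are only finitely many fields $\sigma K$ with $\sigma\in H_0$. Their compositum $K'$ is finite over $K$ and stable under $H_0$. The group $H_0/\Gal(\Omega/K')$ is finite and acts faithfully on $K'$. By Artin's theorem, it is the Galois group of $K'/K_0$.
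\end{proof}

A \emph{place} is a valuation ring $v\ne\Omega$ of $\Omega$ containing $\C$. For a subgroup $E\subseteq\mathcal A$, we write $E_v$ for the stabilizer of $v$ in $E$. If $L\subset\Omega$ is the function field of a compact Riemann surface, then the places over a given point of this surface form one orbit of $\Gal(\Omega/L)$. If $L\subseteq L'$ corresponds to a holomorphic map $h$, and $v$ lies over a point $z$ of its source, then
\begin{equation}\label{ine}
[\Gal(\Omega/L)_v:\Gal(\Omega/L')_v]=\deg_zh .
\end{equation}
If $v$ lies over $z\in Z_\sigma$, then $v$ lies over $f(z)$ and $\sigma^{-1}v$ lies over $g(z)$.

\subsection{Orbifolds}
An \emph{orbifold} $\O=(X,\nu)$ consists of a compact Riemann surface and a function $\nu:X\to\mathbb N\cup\{\infty\}$ equal to one outside a finite set. Points with $\nu=\infty$ are regarded as punctures. A map $f:(X',\nu')\to(X,\nu)$ is a \emph{covering} if $\nu(f(z))=\nu'(z)\deg_zf$ for all $z$.

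The orbifold is \emph{good} if it has a universal covering $\theta:U\to\O$, where $U$ is $\C\P^1$, $\C$, or $\H$. This is the case if $\O$ has a puncture, or if it is covered by a compact surface with $\nu'\equiv1$. We denote the deck group of $\theta$ by $\Gamma$. If $U=\H$, then $\Gamma$ has finite covolume and $X=X_\Gamma$.

For $\gamma\in\Aut(U)$ commensurating $\Gamma$, let $T_\gamma$ be the closure of
\[
\{(\theta(\tau),\theta(\gamma\tau)):\tau\in U\}.
\]
This is a correspondence, which determines and is determined by $\Gamma\gamma\Gamma$. For $U=\H$ it is called a \emph{Hecke correspondence}. By Margulis' theorem \cite[Chapter IX]{mar}, a Fuchsian group of finite covolume is arithmetic if and only if it has infinite index in its commensurator.

A correspondence $Z$ is \emph{\'etale on $\O$} if there is a function $\nu_Z$ for which both $f$ and $g$ are coverings $(Z,\nu_Z)\to\O$.

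\begin{lemma}\label{hecke}
If $\O$ is good, then every \'etale correspondence on $\O$ has the form $T_\gamma$.
\end{lemma}

\begin{proof}
Since $f$ is a covering, $\theta=f\circ\theta_Z$ for a universal covering $\theta_Z$ of $(Z,\nu_Z)$. Then $g\circ\theta_Z$ is also a universal covering of $\O$, so it equals $\theta\circ\gamma$ for some $\gamma\in\Aut(U)$. The deck group of $\theta_Z$ has finite index in both $\Gamma$ and $\gamma^{-1}\Gamma\gamma$.
\end{proof}

\subsection{Projective structures}
A meromorphic projective structure $P$ on $X$ defines, by \eqref{rule}, an element $P_x\in\Omega$ for every non-constant $x\in\Omega$. The group $\mathcal A$ acts on such assignments by $(\sigma P)_{\sigma x}=\sigma(P_x)$. Let $G_P$ be the stabilizer of $P$. It contains $H$, and $Z_\sigma$ is a symmetry if and only if $\sigma\in G_P$. In particular, the symmetries form a closed set.

Pulling $P$ back to another surface leaves $G_P$ unchanged and replaces $H$ by a subgroup of finite index. So $P$ has finitely many symmetries if and only if any of its pullbacks does. In the other direction, suppose that the group $H_0$ of Lemma~\ref{artin} is contained in $G_P$. Then $P_x\in K_0$ for $x\in K_0$, so $P$ descends to the surface with function field $K_0$.

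\begin{lemma}\label{loc}
Let $Z$ be a symmetry of $P$ and $z\in Z$. If neither $f(z)$ nor $g(z)$ is a pole of $P$, then $\deg_zf=\deg_zg=1$.
\end{lemma}

\begin{proof}
Near $f(z)$ and $g(z)$ there are local coordinates $u_1$ and $u_2$ in which $P$ vanishes. Since $f^*P=g^*P$, the functions $u_1\circ f$ and $u_2\circ g$ have the same Schwarzian derivative, so they differ by a M\"obius transformation. Hence $g=h\circ f$ near $z$, where $h$ is a germ of a biholomorphism. The map $(f,g)$ is generically injective. Therefore $f$ and $g$ are generically injective near $z$, which proves the lemma.
\end{proof}

\section{Proof and applications of Theorem~\ref{main}}\label{s3}

\subsection{Construction of the orbifold}
We need a variant of Dietzmann's lemma. Topological versions of it are due to U\v sakov and Wang (see \cite{wang}).

\begin{lemma}\label{diet}
Let $H\subseteq G$ be groups, and let $C\subseteq G$ be a non-empty union of subgroups which is invariant under conjugation by $G$. If $C$ is contained in finitely many left cosets of $H$, then $H$ has finite index in $\langle C\rangle H$.
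\end{lemma}

\begin{proof}
Choose $c_1,\dots,c_m\in C$ with $C\subseteq\bigcup c_iH$. Let $x_1,\dots,x_n\in C$. Writing $x_1=c_{i_1}h$ with $h\in H$, we get
\[
x_1\cdots x_nH=c_{i_1}(hx_2h^{-1})\cdots(hx_nh^{-1})H .
\]
By induction, this coset has the form $c_{i_1}\cdots c_{i_n}H$. If $n>m$, then some element $c$ occurs twice in this product. Since $c^2\in C$ and
\[
c\,y_1\cdots y_k\,c=c^2(c^{-1}y_1c)\cdots(c^{-1}y_kc),
\]
the coset is represented by a product of $n-1$ elements of $C$. As $1\in C=C^{-1}$, every coset in $\langle C\rangle H$ has the form $c_{i_1}\cdots c_{i_m}H$.
\end{proof}

The next theorem does not involve projective structures.

\begin{theorem}\label{orb}
Let $\F$ be a closed set of correspondences on $X$. Suppose that there is a finite set $S\subset X$ such that, for all $Z\in\F$ and $z\in Z$,
\begin{equation}\label{hyp}
f(z),g(z)\notin S\quad\Longrightarrow\quad\deg_zf=\deg_zg=1 .
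\end{equation}
Then there are a holomorphic map $\pi:X\to X_0$ and a good orbifold $\O=(X_0,\nu)$ with the following properties. The components of the curve $\pi(x)=\pi(y)$ belong to $\F$, and for every $Z\in\F$ the correspondence $(\pi\times\pi)(Z)$ is \'etale on $\O$.
\end{theorem}

\begin{proof}
Let $G$ be the group corresponding to $\F$, and let $V$ be the set of places over $X\setminus S$. Suppose that $\sigma\in G$ and that both $v$ and $\sigma^{-1}v$ are in $V$. Applying \eqref{hyp} and \eqref{ine} to the point of $Z_\sigma$ under $v$, we obtain
\[
H_v=(H\cap\sigma H\sigma^{-1})_v=(\sigma H\sigma^{-1})_v=\sigma H_{\sigma^{-1}v}\,\sigma^{-1}.
\]
Consequently, for a place $w=\sigma v$ with $\sigma\in G$ and $v\in V$, the group
\[
J_w=\sigma H_v\sigma^{-1}
\]
depends only on $w$. Clearly $J_{\tau w}=\tau J_w\tau^{-1}$ for $\tau\in G$. So the union $C$ of the groups $J_w$, $w\in GV$, is invariant under conjugation by $G$.

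For $w\in V$ we have $J_w\subseteq H$. The remaining places of $GV$ lie over $S$, and thus form finitely many $H$-orbits. Let $\sigma_iv_i$, with $\sigma_i\in G$ and $v_i\in V$, be representatives of these orbits. Then
\[
C\subseteq H\cup\bigcup_iH\sigma_iH\sigma_i^{-1}H .
\]
Every double coset of $H$ is a finite union of left cosets, and hence so is the right-hand side. By Lemma~\ref{diet}, the group $H_0=\langle C\rangle H\subseteq G$ contains $H$ with finite index. Lemma~\ref{artin} now gives a map $\pi:X\to X_0$ such that $H_0=\Gal(\Omega/K_0)$, where $K_0$ is the function field of $X_0$. The components of $\pi(x)=\pi(y)$ are the $Z_\sigma$ with $\sigma\in H_0$, so they belong to $\F$.

Next, set
\[
N=\bigcap_{\sigma\in G}\sigma H_0\sigma^{-1}.
\]
This is a closed subgroup of $H_0$, whose fixed field is the compositum of all the fields $\sigma K_0$. It is normal in $G$ and contains $C$. For $x\in X_0$, define
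\[
\nu(x)=[(H_0)_v:N_v]\in\mathbb N\cup\{\infty\},
\]
where $v$ is any place over $x$. If $x\notin\pi(S)$ and $x$ is not a critical value of $\pi$, then $(H_0)_v=H_v=J_v\subseteq N$, so $\nu(x)=1$. Thus $\O=(X_0,\nu)$ is an orbifold.

Let $\sigma\in G$. The correspondence $Z=(\pi\times\pi)(Z_\sigma)$ has function field $K_0\cdot\sigma K_0$, which is the fixed field of $E=H_0\cap\sigma H_0\sigma^{-1}\supseteq N$. For a place $v$ over $z\in Z$, put $\nu_Z(z)=[E_v:N_v]$. By \eqref{ine} and the normality of $N$,
\begin{align*}
\nu(f(z))&=[(H_0)_v:N_v]=\nu_Z(z)\deg_zf,\\
\nu(g(z))&=[(H_0)_{\sigma^{-1}v}:N_{\sigma^{-1}v}]=[(\sigma H_0\sigma^{-1})_v:N_v]=\nu_Z(z)\deg_zg .
\end{align*}
Hence $Z$ is \'etale on $\O$.

It remains to show that $\O$ is good, and we may assume that it has no punctures. Choose one place $v$ over each of the finitely many points with $\nu>1$. The groups $(H_0)_v/N_v$ are finite subgroups of the profinite group $H_0/N$. So there is an open normal subgroup $H_1\supseteq N$ of $H_0$ with $(H_1)_v=N_v$ for the chosen places. This equality then holds for all places: by conjugation over the points with $\nu>1$, and trivially elsewhere. By \eqref{ine}, the Galois covering of $X_0$ defined by $H_1$ has local degree $\nu(x)$ at every point over $x$. Therefore $\O$ is good.
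\end{proof}

\begin{corollary}\label{inf}
In Theorem~\ref{orb}, assume that $\F$ is infinite, and let $\theta:U\to\O$ be a universal covering with deck group $\Gamma$. Then each $(\pi\times\pi)(Z)$, $Z\in\F$, has the form $T_\gamma$. These elements $\gamma$, together with $\Gamma$, generate a group $\Lambda$ in which $\Gamma$ has infinite index. If $U=\H$, then $\Gamma$ is arithmetic.
\end{corollary}

\begin{proof}
The map $Z\mapsto(\pi\times\pi)(Z)$ is finite-to-one. By Lemma~\ref{hecke}, we obtain infinitely many double cosets of $\Gamma$ in its commensurator. The last assertion follows from Margulis' theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If $P$ has finitely many symmetries, we apply Lemma~\ref{artin} to $H_0=G_P$. Then $P$ descends to $X_0$, and case I holds.

Suppose that there are infinitely many symmetries. By Lemma~\ref{loc}, they satisfy \eqref{hyp}, with $S$ the set of poles of $P$. Take $\pi$, $\theta$, $\Gamma$, and $\Lambda$ as in Corollary~\ref{inf}. Since $H_0\subseteq G_P$, we have $P=\pi^*P_0$, and the images of the symmetries of $P$ are symmetries of $P_0$. Hence $\theta^*P_0$ is invariant under $\Lambda$. Let $Q(\tau)$ be its expression in the standard coordinate of $U$. As $\Lambda$ consists of M\"obius transformations,
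\begin{equation}\label{inv}
Q(\gamma\tau)\,\gamma'(\tau)^2=Q(\tau),\qquad\gamma\in\Lambda .
\end{equation}
We distinguish three cases.

Let first $U=\H$. Then $\Gamma$ is arithmetic. The group $\Lambda$ is not discrete, since it contains a lattice with infinite index. The Lie algebra of its closure is therefore non-zero. It is normalized by the Zariski dense group $\Gamma$, so $\Lambda$ is dense in $PSL_2(\R)$. Thus \eqref{inv} holds for all real translations and dilations, which forces $Q=0$. This is case II.

Let now $U=\C$, with $\Gamma$ infinite. The translations in $\Gamma$ form a non-zero discrete subgroup $\Pi_0$ of finite index. The group $A=\C/\Pi_0$ is $\C^*$ or an elliptic curve. The map $\theta$ induces a holomorphic map $\bar A\to X_0$, and $Q$ is a meromorphic function on $\bar A$.

Suppose that $Q$ is not constant. Then its group of periods $\Pi$ contains $\Pi_0$ with finite index. If $\gamma(\tau)=a\tau+b$ is in $\Lambda$, then \eqref{inv} gives $a\Pi=\Pi$, which leaves finitely many possibilities for $a$. If $a=1$, then $b\in\Pi$. Hence $[\Lambda:\Pi_0]<\infty$, a contradiction. So $Q$ is constant, and we are in case III.

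Finally, let $\Gamma$ be finite. Then $\theta$ extends to a holomorphic map $\C\P^1\to X_0$, and $Q$ is rational. The stabilizer of $Q\,d\tau^2$ in $PGL_2(\C)$ is an infinite algebraic group. After a M\"obius change of coordinate, it contains all maps $\tau\mapsto\tau+b$ or all maps $\tau\mapsto a\tau$. This is case III with $A=\C$ or $A=\C^*$.

Conversely, in case II the Hecke correspondences give infinitely many symmetries of $P_\Gamma$. In case III the translations give infinitely many symmetries of $\theta^*P_0$. Since finiteness of the set of symmetries is invariant under pullback, the proof is complete. \qed

\subsection{Applications to Schwarzian equations}
We use the following result (\cite{cfn}, \cite{bcfn1}; see also \cite{bcfn2}).

\begin{theorem}\label{known}
Let \eqref{sch} be irreducible. Then $Y_R$ is strongly minimal. If $y_1,\dots,y_n\in Y_R$ are dependent, then $F(y_i,y_j)=0$ for some $i\ne j$ and some non-zero polynomial $F$ with complex coefficients.
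\end{theorem}

\begin{proof}[Proof of Theorem~\ref{cat}]
Let $P$ be the structure on $\C\P^1$ with $P_y=R$. Let $y_1\in Y_R$, and let $y_2$ be non-constant and algebraic over $\C(y_1)$. Then $(y_1,y_2)$ is a generic point of a unique correspondence $Z$. By the chain rule
\[
\{y_2,t\}=\{y_2,y_1\}(y_1')^2+\{y_1,t\},
\]
we have $y_2\in Y_R$ if and only if
\[
R(y_1)=R(y_2)(dy_2/dy_1)^2+\{y_2,y_1\},
\]
that is, if and only if $Z$ is a symmetry of $P$.

We apply Theorem~\ref{main} to $P$, noting that $X_0$ has genus zero. Case I and Theorem~\ref{known} give alternative 1). Case II gives alternative 2), since distinct symmetries produce distinct solutions dependent with $y_1$.

It remains to exclude case III. Let $\tau$ be a local coordinate on $A$ such that $d\tau$ is an invariant differential. Regarded as a function of $y$, it has an algebraic derivative $\tau_y$. Since $P_\tau$ is constant, the equation $\{u,y\}=R$ has a solution $u=\tau$ or $u=e^{\lambda\tau}$. In both cases $-u_{yy}/2u_y$ is algebraic. This function solves the Riccati equation, contrary to irreducibility.
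\end{proof}

\begin{proof}[Proof of Corollary~\ref{fin}]
In alternative 2), we may replace $\Gamma$ by a maximal Fuchsian group containing it. This group is again arithmetic and of genus zero. By the theorem of Long, Maclachlan, and Reid \cite{lmr}, there are only finitely many conjugacy classes of such groups. This gives the required list.

Let $\O=(X_\Gamma,\nu)$ be the orbifold of $\Gamma$. At a point $x\in\C\P^1$, put
\[
\alpha(x)=\deg_x\pi/\nu(\pi(x)),
\]
with $\alpha(x)=0$ over a cusp. In a suitable local coordinate $z$ at $x$, we have $P_z=(1-\alpha(x)^2)/2z^2$. So $x$ is singular exactly when $\alpha(x)\ne1$, and it is then a regular singular point with rational exponent difference $\alpha(x)$. The Riemann--Hurwitz formula gives
\[
\sum_{i=1}^s(1-\alpha_i)-2=\deg\pi\cdot\Bigl(-2+\sum_{x\in X_\Gamma}\Bigl(1-\frac1{\nu(x)}\Bigr)\Bigr)\ge\frac{\deg\pi}{42}.
\]
Hence $\sum(1-\alpha_i)>2$ and $\deg\pi\le42(s-2)$. Since only finitely many values of $\nu$ occur, the last assertion follows.
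\end{proof}

\section{Proof of Theorem~\ref{six}}\label{s4}

Let $B$ be the quaternion algebra over $F=\Q(\sqrt2)$ ramified exactly at one prime above $7$ and one prime above $17$. Both rational primes split in $F$, so $B$ is not isomorphic to its Galois conjugate $B'$. Put $\G=\mathrm{Res}_{F/\Q}PGL_1(B)$, so that $\G(\R)=PGL_2(\R)^2$. For a torsion-free congruence subgroup $\Gamma\subset\G(\Q)^+$, the quotient $\mathcal S=\Gamma\backslash\H^2$ is a smooth projective Shimura surface.

Recall that a weakly special subvariety of $(\H^2)^n$ is a complex totally geodesic orbit of $\mathbf L(\R)^+$, where $\mathbf L\subseteq\G^n$ is a connected semisimple $\Q$-subgroup. We write the points of $(\H^2)^n$ as $(x_1,\dots,x_n)$, with $x_i\in\H^2$.

\begin{lemma}\label{ws}
A proper weakly special subvariety of $(\H^2)^n$ is contained in a set $x_i=\mathrm{const}$, or in a set $x_j=\gamma x_i$ with $i\ne j$ and $\gamma\in\G(\Q)^+$.
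\end{lemma}

\begin{proof}
Over $F$, we have $\G=PGL_1(B)\times PGL_1(B')$, and Galois conjugation exchanges the factors. So a non-trivial connected semisimple $\Q$-subgroup of $\G$ surjects onto both factors. If it were proper, it would be the graph of an $F$-isomorphism between them, giving $B\cong B'$. For the same reason, every $\Q$-automorphism of $\G$ preserves the factors, and is therefore conjugation by an element of $\G(\Q)$.

Thus each projection of $\mathbf L$ to $\G$ is trivial or surjective. A trivial projection makes some $x_i$ constant. If all projections are surjective and $\mathbf L\ne\G^n$, then by Goursat's lemma the projection of $\mathbf L$ to some pair of factors is the graph of conjugation by an element $\gamma\in\G(\Q)$. The only totally geodesic orbit of this group is the graph of the isometry of $\H^2$ induced by $\gamma$. It is complex only if $\gamma\in\G(\Q)^+$.
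\end{proof}

Let $J=\{g\in PGL_2(\C):g(0)\in\H\}$, which we identify with the space of $2$-jets of local biholomorphisms $(\C,0)\to\H$. The six-dimensional manifold $M=\Gamma\backslash J^2$ is a principal bundle over $\mathcal S$, with a linear algebraic structure group. By GAGA it is an irreducible algebraic variety. For the same reason, the vector fields on $M$ induced by left-invariant vector fields on $PGL_2(\C)^2$ are algebraic.

Let $D_1$ and $D_2$ be the fields generating the flow $g\mapsto g(\,\cdot+t)$ on the two factors. Our equation is
\begin{equation}\label{ode}
m'=D(m),\qquad D=D_1+D_2 .
\end{equation}
Its integral curves are the $2$-jets of the maps $t\mapsto(g_1(t),g_2(t))$, where $g_1$ and $g_2$ are M\"obius transformations. The graph of $\gamma\in\G(\Q)^+$ defines an irreducible subvariety $M_\gamma\subset M^2$. It is finite over both factors and invariant under the diagonal vector field. There are countably infinitely many such subvarieties.

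\begin{lemma}\label{dense}
An integral curve $(m_1(t),\dots,m_n(t))$ in $M^n$ is Zariski dense, unless some pair $(m_i,m_j)$ with $i\ne j$ lies in some $M_\gamma$.
\end{lemma}

\begin{proof}
Assume that no pair lies in any $M_\gamma$, and let $V\subset(\H^2)^n$ be the curve underlying a lift of the given one. By Lemma~\ref{ws}, it lies in no proper weakly special subvariety. Choose generators $h_k$ of the function field of $\mathcal S^n$ which are pulled back from the factors and are defined at some point of $V$.

We apply the Ax--Schanuel theorem with derivatives \cite[Theorem 1.3]{mpt}. It states that, for such $V$, the restrictions to $V$ of the coordinates, the functions $h_k$, and their partial derivatives of order at most two generate a field of transcendence degree at least $\dim\G^n+\dim V=6n+1$.

If $h$ is a rational function on $\mathcal S$, then $D_kh$ and $D_kD_lh$ are rational on $M$. Along an integral curve, we have
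\[
D_kh=g_k'\,\partial_kh,\qquad
D_k^2h=(g_k')^2\,\partial_k^2h+g_k''\,\partial_kh,\qquad
D_1D_2h=g_1'g_2'\,\partial_1\partial_2h,
\]
and the $g_k$ are rational in $t$. So all the restrictions above lie in $\C(t,m_1(t),\dots,m_n(t))$. It follows that $\C(m_1(t),\dots,m_n(t))$ has transcendence degree $6n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{six}]
Let $Y$ be the set of solutions of \eqref{ode} in a differentially closed field containing $\C$ among its constants. Call two solutions \emph{equivalent} if they form a point of some $M_\gamma$. Equivalent solutions are algebraic over each other.

Let $m_1,\dots,m_n\in Y$ be pairwise inequivalent. The Zariski closure $W\subseteq M^n$ of this tuple over $\C$ is irreducible and invariant. The conditions of equivalence cut out countably many proper closed subsets of $W$, so some complex point of $W$ avoids them all. The integral curve through this point lies in $W$ and is dense by Lemma~\ref{dense}. Hence $W=M^n$. We conclude that any finite set of solutions generates a field of transcendence degree $6r$ over $\C$, where $r$ is the number of its equivalence classes.

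In particular, a solution has transcendence degree $0$ or $6$ over any finite set of other solutions. The same then holds over any differential field containing $\C$. Indeed, the canonical base of a stationary type is algebraic over finitely many of its independent realizations (see \cite[Chapter 1]{pil}). As $M$ is irreducible, there is only one type of transcendence degree six over a given field. So $Y$ is strongly minimal.

By the formula $6r$, the set $Y$ is geometrically trivial. It is not $\omega$-categorical, since the equivalence classes are infinite. Finally, non-orthogonal strongly minimal sets have generic points which are algebraic over each other over some differential field. They therefore have the same order, whereas \eqref{sch} has order three.
\end{proof}

\section{Ritt's theorem for algebraic functions}\label{s5}

Let $\Omega$ be the algebraic closure of $\C(z)$ in the field of formal Puiseux series. After a compatible choice of roots of $\phi$, the substitution $\sigma h=h\circ\phi$ is defined on Puiseux series and induces an automorphism of $\Omega$. The elements $\sigma^kz$, $k\ge0$, are distinct. Hence $\sigma$ fixes no non-constant $h\in\Omega$, since otherwise they would all be conjugate over $\C(h)$.

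The following reduction is modeled on Casale's treatment of rational maps \cite{cas}.

\begin{lemma}\label{red}
Under the assumptions of Theorem~\ref{ritt}, there is $Q\in\Omega$ such that
\begin{equation}\label{coc}
\sigma(Q)\,(\phi')^2+\{\phi,z\}=Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $G_n$ be the linear algebraic group of series $c_1\epsilon+\dots+c_n\epsilon^n$, $c_1\ne0$, under composition modulo $\epsilon^{n+1}$. We identify $c\in\C^*$ with $c\epsilon$. Set
\[
\Phi=\sum_{i=1}^n\frac{\phi^{(i)}}{i!}\,\epsilon^i,\qquad
u=\sum_{i=1}^n\frac{w^{(i-1)}}{i!}\,\epsilon^i .
\]
By \eqref{jul} and the chain rule, $\sigma(u)\circ\Phi=a\circ u$. So the inverse $Y$ of $u$ in $G_n$ satisfies $\sigma(Y)=\Phi\circ Y\circ a^{-1}$.

Extend $\sigma$ to the ring $\Omega[G_n]$ by sending the tautological point $\mathbf Y$ to $\Phi\circ\mathbf Y$. The ideal $I$ of functions vanishing at all the points $Y\circ c$, $c\in\C^*$, is proper and $\sigma$-stable. Since $w$ is differentially algebraic, $I\ne0$ for large $n$. We fix such an $n\ge3$.

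A maximal $\sigma$-stable ideal containing $I$ defines a Picard--Vessiot ring for the equation $\sigma\mathbf Y=\Phi\circ\mathbf Y$. By \cite[Theorem 1.13]{vps}, its zero set is a torsor over $\Omega$ under an algebraic subgroup $\Delta\subseteq G_n$ defined over $\C$. Moreover, $\Delta\ne G_n$ because $I\ne0$. As $\Omega$ is algebraically closed, the torsor has an $\Omega$-point. Its inverse $b=\sum b_i\epsilon^i$ satisfies
\begin{equation}\label{gauge}
\sigma(b)\circ\Phi=\delta\circ b,\qquad\delta=\sum\delta_i\epsilon^i\in\Delta(\Omega).
\end{equation}
Changing $b$ by a constant element, we may replace $\Delta$ by any conjugate.

The image $\Delta_3$ of $\Delta$ in $G_3$ is a proper subgroup. Otherwise, after conjugation, $\Delta$ contains the torus $\C^*$. Its Lie algebra is then graded and contains $\epsilon\partial_\epsilon$, $\epsilon^2\partial_\epsilon$, and $\epsilon^3\partial_\epsilon$, which generate the Lie algebra of $G_n$.

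Now $G_3=\C^*\ltimes\C^2$, where $\C^*$ acts on $\C^2$ with two distinct weights. The two weight spaces are defined by $c_2=0$ and by $c_3=c_2^2$. If $\Delta_3$ surjects onto $\C^*$, then up to conjugation it is the product of $\C^*$ and a subgroup of one weight space. Hence we may assume that one of the following holds: $\delta_1$ is a root of unity; $\delta_2=0$; or the Schwarzian derivative of $\delta$ vanishes at $\epsilon=0$.

In the third case, let $Q$ be the Schwarzian derivative of $b$ at $\epsilon=0$. Then \eqref{coc} follows from \eqref{gauge} by the chain rule. In the first two cases, set $\eta=b_1'/b_1$ and $\eta=2b_2/b_1$, respectively. Then \eqref{gauge} gives
\[
\sigma(\eta)\,\phi'+\phi''/\phi'=\eta,
\]
and $Q=\eta'-\eta^2/2$ satisfies \eqref{coc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ritt}]
Let $X$ be the surface with function field $\C(z,Q)$, and let $P$ be the structure on $X$ with $P_z=Q$. Equality \eqref{coc} says that $\sigma\in G_P$. The cosets $\sigma^kH$ are distinct, so $P$ has infinitely many symmetries. By Lemma~\ref{loc} and Corollary~\ref{inf}, the image of $Z_\sigma$ under some $\pi\times\pi$ has the form $T_\gamma$. If $U=\H$, this is type 2).

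Otherwise, let $\bar A\to X_0$ be the map induced by $\theta$, as in the proof of Theorem~\ref{main}. We lift $\pi$ to an algebraic function with values in $\bar A$. Then $(\pi,\sigma\pi)$ lies on a component of the preimage of $T_\gamma$ in $\bar A\times\bar A$. This component is the closure of the image of the graph of some $\gamma_1\in\Gamma\gamma\Gamma$. If $\Gamma$ is finite, we choose a coordinate on $\C\P^1$ in which $\gamma_1$ fixes $\infty$, and take $A=\C$. In all cases $\gamma_1$ is then an affine map of $\C$, and the image of its graph is a coset of a one-dimensional algebraic subgroup of $A\times A$. This is type 1).
\end{proof}

\end{document}
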